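\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\typ}{\mathrm{typ}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Short intervals for almost every surface]{Closed geodesics in short intervals for almost every hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed geodesics on a hyperbolic surface of fixed genus $g\ge2$, chosen at random with respect to the Weil--Petersson measure. We show that almost surely the weighted number of closed geodesics with norm in $(x,x+H]$ is asymptotic to $H$ for almost all $x$, as soon as $H\ge x^\eps$. This is an analogue of Selberg's theorem on primes, and it fails for arithmetic surfaces. It establishes, for almost all intervals, a prediction of Rudnick.

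We also show that in every genus the classical exponent $3/4$ in the Prime Geodesic Theorem can almost surely be lowered, and that for $g\ge3$ every interval of length $x^{1/2+\eps}$ contains asymptotically at least the expected number of geodesics. The proofs rest on square-root cancellation in exponential sums formed from the Taylor coefficients of the length functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: Short intervals in fixed genus}

We ask how short an interval can be if the closed geodesics of a given hyperbolic surface are to be evenly distributed in it. We show that for almost every surface, of any genus, the answer for typical intervals is the one familiar from prime numbers.

\subsection{Primes}
On the Riemann Hypothesis, the Prime Number Theorem holds in every interval $(x,x+H]$ with $x^{1/2+\eps}\le H\le x$. Under the same hypothesis, Selberg \cite{Selberg} proved that it holds in almost all intervals for much smaller $H$, in particular for $H=x^\eps$.

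\subsection{Closed geodesics}
Let $M$ be a closed hyperbolic surface of genus $g\ge2$. For an oriented closed geodesic $\gamma$ of length $\ell_\gamma$, the norm is $e^{\ell_\gamma}$, and $\Lambda(\gamma)$ denotes the length of the underlying primitive geodesic. Put
\[
\Psi_M(x)=\sum_{e^{\ell_\gamma}\le x}\Lambda(\gamma),\qquad \Psi_M(x;H)=\Psi_M(x+H)-\Psi_M(x).
\]
The Prime Geodesic Theorem of Selberg and Huber (see \cite{Huber,Randol}) states that
\begin{equation}\label{PGT}
\Psi_M(x)=\sum_{1/2<s_j\le1}\frac{x^{s_j}}{s_j}+O_M(x^{3/4}),
\end{equation}
where $s_j(1-s_j)$ runs over the Laplace eigenvalues below $1/4$, and $s_0=1$. It gives
\begin{equation}\label{short}
\Psi_M(x;H)\sim H
\end{equation}
for $H\le x$ with $H/x^{3/4}\to\infty$. The mean square bound of Cherubini and Guerreiro \cite{CG} gives \eqref{short} for almost all $x$ when $H\ge x^{2/3+\eps}$.

For congruence groups, number theory yields more. The exponent $3/4$ was lowered in \cite{Iwaniec,LS95,SY}, and most recently to about $0.6936$ by Acosta Reche \cite{AR}. For the modular surface, Bykovskii \cite{Byk} proved \eqref{short} for $H\ge x^{1/2+\eps}$. However, an arithmetic surface has only $O(x^{1/2})$ distinct norms up to $x$ \cite{LS94}, so most intervals of length $o(x^{1/2})$ contain none.

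\subsection{Random surfaces}
Rudnick \cite{Rudnick} suggested that on a generic surface \eqref{short} should hold for $H=x^\eps$. As evidence, he averaged over the moduli space $\Mg$ with the Weil--Petersson measure, and showed that the variance of $\Psi_M(x;H)$ is asymptotic to $2H\log x$ when first $g\to\infty$ and then $x\to\infty$. Leung \cite{Leung} proved a central limit theorem in the same iterated limit. Both works rely on Mirzakhani and Petri \cite{MP}. Wu and Xue \cite{WX} obtained a version of \eqref{PGT}, with exponent $3/4+\eps$, which is uniform for most surfaces of large genus. These results leave open what happens below the classical thresholds when the surface is fixed and $x\to\infty$.

From now on $g\ge2$ is fixed and arbitrary, and ``almost every $M$'' refers to the Weil--Petersson measure. Our main result is:

\begin{thm}\label{thm:aa}
For almost every $M\in\Mg$ and every $\eps>0$ there is $\delta>0$ such that, uniformly for $X^\eps\le H\le X$,
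\[
\frac1X\int_X^{2X}\big|\Psi_M(x;H)-H\big|\,dx\ll_{M,\eps} HX^{-\delta}.
\]
\end{thm}

Thus \eqref{short} holds for all $x\in[X,2X]$ outside a set of measure $O(X^{1-\delta/2})$. The next two theorems allow no exceptional $x$.

\begin{thm}\label{thm:pgt}
For every compact set $\mathcal K\subset\Mg$ there is $\delta>0$ such that almost every $M\in\mathcal K$ satisfies
\[
\Psi_M(x)=\sum_{1/2<s_j\le1}\frac{x^{s_j}}{s_j}+O_M(x^{3/4-\delta}).
\]
\end{thm}

We know of no power saving over \eqref{PGT} in the literature for non-arithmetic closed surfaces.

\begin{thm}\label{thm:lower}
Let $\theta_2=11/18$, and $\theta_g=1/2$ for $g\ge3$. For almost every $M\in\Mg$ and every $\eps>0$ there is $\delta>0$ such that
\[
\Psi_M(x;H)\ge(1-x^{-\delta})H
\]
for all large $x$ and all $x^{\theta_g+\eps}\le H\le x$.
\end{thm}

We do not compute $\delta$. We also do not prove \eqref{short} in \emph{every} interval of length $x^\eps$, or an asymptotic formula for the variance in fixed genus.

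\subsection{The method}
Consider $\sum_\gamma e^{it\ell_\gamma}$ over geodesics of norm about $X$. The trace formula bounds it by $X^{1/2}|t|$, apart from the main terms. Averaging its square over $t$ and over the surface leaves the pairs of geodesics whose length functions on Teichm\"uller space nearly agree to first order. To count these pairs we bound exponential sums in which $t\ell_\gamma$ is replaced by a linear functional $\xi$ of the Taylor coefficients of $\ell_\gamma$.

Along a typical geodesic the gradient of the length performs a random walk. After passing to the small scale at which $\xi$ stops oscillating, this walk turns $\xi$ almost into a multiple of the constant term, and the classical large sieve applies. We obtain square-root cancellation after removing about $X^{1-\kappa}$ exceptional geodesics, for a small $\kappa>0$.

For Theorem~\ref{thm:pgt} the exceptional geodesics are too numerous to discard. However, each of them can be recognized from a segment of length about $\frac16\log X$. This is shorter than $\log |t|$ in the decisive range $|t|\approx X^{1/4}$. As a result, the bound $X^{1/2}|t|$ improves by a power of $X$ on the exceptional set, with no averaging at all.

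\subsection{Related work}
Cancellation between the branches of a transfer operator goes back to Dolgopyat \cite{Dolgopyat}. The closest result in spirit is Tsujii's bound \cite{Tsujii} for the remainder in the prime orbit theorem of expanding semiflows with a generic roof function, where the space of parameters is infinite dimensional. We pass from operators to periodic orbits by a telescoping argument of Ruelle \cite{Ruelle}. The principle that rare trajectories carry few quantum states appears in Anantharaman \cite{Anantharaman}. Averaging over a finite dimensional moduli space was used by Sarnak \cite{Sarnak} for the spectra of flat tori. For the length spectra of generic hyperbolic surfaces, see also \cite{DJ,Hao}.

\section{Background: Coding geodesics and their jets}

\subsection{The Bowen--Series map}
Our theorems are local on Teichm\"uller space. Fix a point $z_0$, real analytic coordinates $z$ in a small ball $U\subset\R^d$ about it, where
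\[
d=6g-6,
\]
and holonomy representations $\rho_z$ depending analytically on $z$. Weil--Petersson null sets are Lebesgue null sets. We will shrink $U$ several times.

We quote the following from \cite{BS,Series81,Series86,Pollicott}. The boundary circle is a union of finitely many closed arcs with disjoint interiors, and there is a Markov map $F$ which on each arc is an element of the Fuchsian group. The transition matrix is aperiodic, and some iterate of $F$ is uniformly expanding. Let $(\Sigma,\tau)$ be the associated one-sided subshift. With finitely many exceptions on either side, its primitive periodic orbits correspond bijectively to the primitive oriented closed geodesics, and the multiplier of an orbit is the norm of the geodesic. The boundary homeomorphism conjugating $\rho_{z_0}$ to $\rho_z$ transports this structure, so $\Sigma$ and the correspondence do not depend on $z$.

Near each arc fix a positively oriented M\"obius coordinate, independent of $z$, in which the arc is a bounded interval. Let $p_z(\omega)$ be the coordinate of the point coded by $\omega\in\Sigma$, and set
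\[
f(\omega)=\log F'(p_z(\omega)),\qquad f_n=\sum_{0\le j<n}f\circ\tau^j .
\]
We write $a,b,c$ for admissible words and also for their cylinders. The number of letters of $c$ is $n(c)$, and the length of the corresponding interval is $|c|$. This defines a measure $|\cdot|$ on $\Sigma$.

Let $\Per_n=\{w:\tau^nw=w\}$, and let $\Per$ be the disjoint union of these sets. For $w\in\Per_n$ put $n(w)=n$ and $\ell_w=f_n(w)$. If $G$ is supported in an interval of bounded length, then
\begin{equation}\label{coding}
\sum_\gamma\Lambda(\gamma)G(\ell_\gamma)=\sum_{w\in\Per}\frac{\ell_w}{n(w)}G(\ell_w)+O(\sup|G|).
\end{equation}

\subsection{Jets}
Fix $K\ge0$. Let $\cA$ be the algebra $\R[s_1,\dots,s_d]$ modulo the monomials of degree greater than $K$, and let $\fm$ be its maximal ideal. Give $\cA$ the $\ell^1$ norm of the coefficients, and write $v^0$ for the constant term of $v\in\cA$.

Given $z\in U$, we replace each analytic function of $z$ by its Taylor polynomial at $z$. Thus $p$, $f$ and $f_n$ now take values in $\cA$. For $w\in\Per_n$ we write $J(w)=f_n(w)$ for the jet of $\ell_w$. Choose a point $\omega_c$ in each cylinder, and put
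\[
\sigma(c)=f_{n(c)}(\omega_c)\in\cA.
\]

\begin{lem}\label{lem:jets}
If $U$ is small, the following hold uniformly in $z\in U$. Here $O(1)$ may denote a bounded element of $\cA$.
\begin{enumerate}
\item[(a)] We have $f=O(1)$, and $f_{n(c)}=\sigma(c)+O(1)$ on $c$. Moreover $|c|\asymp e^{-\sigma^0(c)}\ll e^{-\chi n(c)}$ for some $\chi>0$.
\item[(b)] If $bc$ is admissible, there is $q_{b,c}=O(1)$ such that for $\omega,\omega'\in c$,
\begin{align*}
p(\omega)-p(\omega')&=e^{-\sigma(c)}O(1),\\
f_{n(b)}(b\omega)-f_{n(b)}(b\omega')&=\big(p(\omega)-p(\omega')\big)\big(q_{b,c}+e^{-\sigma(c)}O(1)\big).
\end{align*}
\item[(c)] Fix $c$, $m$ and $\lambda$. Among the words $b$ with $n(b)=m$ and $|\sigma^0(b)-\lambda|\le1$, only $O(1)$ have $q_{b,c}^0$ in any given interval of length $e^{-\lambda}$.
\end{enumerate}
\end{lem}

\begin{proof}
There are $r>0$ and a complex neighbourhood of $z_0$ with the following property. Every inverse branch $G$ of every iterate $F^n$ is holomorphic in $(z,u)$, for complex $u$ within distance $r$ of its interval of definition, and $G'=\partial_uG\ll e^{-\chi n}$. Indeed, it suffices to arrange this for the finitely many branches of one strongly expanding iterate, and then to compose them.

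By the chain rule, $\Phi=-\log G'$ has $\partial_u\Phi$ bounded uniformly in $G$. After decreasing $r$, so is $\partial_u^2\Phi$. The point $p_z(\omega)$ is a uniform limit of values of inverse branches, hence is a bounded holomorphic function of $z$. Taylor's formula in $u$ now gives (a) and (b), with $q_{b,c}=\partial_u\Phi(p(\omega_c))$ for the branch which prefixes $b$. It gives them as identities between holomorphic functions of $z$, in which each $O(1)$ is a bounded holomorphic function. Cauchy's estimates turn these into the assertions about jets.

For (c), take two such words $b,\tilde b$ with the same first letter and with $|q^0_{b,c}-q^0_{\tilde b,c}|\le e^{-\lambda}$. Let $G,\tilde G$ be their branches, and let $u=p^0(\omega_c)$. At the point $G(u)$, the M\"obius map $A=\tilde G G^{-1}$ has bounded value, $A'\asymp1$, and
\[
A''/A'=(q^0_{b,c}-q^0_{\tilde b,c})/G'(u)=O(1).
\]
So $A$ lies in a fixed compact subset of $\mathrm{PSL}_2(\R)$. It also lies in a fixed conjugate of the image of $\rho_z$, which is discrete, uniformly in $z$. This leaves $O(1)$ possibilities for $A$, and distinct words give distinct branches.
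\end{proof}

By (a), $\sigma(bc)=\sigma(b)+\sigma(c)+O(1)$ and $|bc|\asymp|b||c|$.

\subsection{Frequencies}
A \emph{frequency} is a linear functional $\xi$ on $\cA$. Let $\|\xi\|$ be its norm and $\|\xi\|_\fm$ the norm of its restriction to $\fm$, so that $\|\xi\|=\max(|\xi(1)|,\|\xi\|_\fm)$. Define
\[
\xi_c(v)=\xi(e^{-\sigma(c)}v).
\]
Since $\fm$ is nilpotent, $\|e^{\mp\sigma(a)}\|\ll n(a)^K|a|^{\pm1}$. Hence if $c'$ is $ca$ or $ac$, where $c$ may be empty,
\begin{equation}\label{scale}
n(a)^{-K}|a|\,\|\xi_c\|\ll\|\xi_{c'}\|\ll n(a)^K|a|\,\|\xi_c\|.
\end{equation}
The same holds for $\|\cdot\|_\fm$, because $\fm$ is an ideal. If $n(a)^K\|\xi_c\|_\fm$ is at most a small constant times $\|\xi_c\|$, the constant term dominates and
\begin{equation}\label{scale2}
\|\xi_{c'}\|\asymp|a|\,\|\xi_c\|.
\end{equation}

Let $\|\xi\|$ be large. A word $c$ is \emph{critical} if $\|\xi_c\|\le1$ and no proper prefix of $c$ has this property. The critical cylinders form a finite partition $\cP$ of $\Sigma$. By \eqref{scale} they satisfy
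\[
\|\xi_c\|\asymp1,\qquad n(c)\asymp\log\|\xi\|,\qquad |c|=\|\xi\|^{-1}(\log\|\xi\|)^{O(1)}.
\]
Given a large integer $m$, call a critical cylinder \emph{regular} if $\|\xi_c\|_\fm\le e^{-m^2}$. When $K=0$, a frequency is a real number $t$, and every critical cylinder is regular and has length $\asymp1/|t|$.

\section{Square-root cancellation}

In this section $C$ and all implied constants depend only on $U$ and $K$. In particular they are independent of $m$.

\begin{prop}\label{prop:sqrt}
Let $m\ge C$, and let $\|\xi\|$ be large in terms of $m$. For $0\le j<n/m$ let $\psi_j$ be a function on $\Sigma$ which is constant on critical cylinders, with $|\psi_j|\le1$. Suppose that all but at most $r$ of the $\psi_j$ vanish outside the regular cylinders. Then for every word $c$ having a critical prefix,
\[
\sum_{w\in\Per_n\cap\, c}e^{-\ell_w/2+i\xi(J(w))}\prod_j\psi_j(\tau^{jm}w)\ll n\Theta,
\]
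where $\Theta=C^{m(r+2)}(Cm^2)^{n/m}$.
\end{prop}

\subsection{A transfer operator}
Let $\dist(\omega,\omega')$ be the length of the smallest cylinder containing $\omega$ and $\omega'$. For a function $u$ on $\Sigma$ put
\[
\|u\|_c=\sup_c|u|+|c|^{1/2}\sup_{\omega\ne\omega'\in c}\frac{|u(\omega)-u(\omega')|}{\dist(\omega,\omega')^{1/2}},
\qquad \|u\|^2=\sum_{c\in\cP}|c|\,\|u\|_c^2 .
\]
The norms $\|\cdot\|_c$ are submultiplicative, and multiplication by $\psi_j$ does not increase $\|u\|$.

For any family of disjoint cylinders $c$ with $\|\xi_c\|\asymp1$ we have
\begin{equation}\label{compare}
\sum_c|c|\,\|u\|_c^2\ll\|u\|^2 .
\end{equation}
Indeed, by \eqref{scale} such a word differs by $O(1)$ letters from any critical word whose cylinder it meets.

For $b\omega$ admissible put
\[
W_b(\omega)=\exp\big(-\tfrac12f^0_{n(b)}(b\omega)+i\xi(f_{n(b)}(b\omega))\big),
\]
and otherwise put $W_b(\omega)=0$. Define $\cL$ by
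\[
\cL^ku(\omega)=\sum_{n(b)=k}W_b(\omega)u(b\omega).
\]
Suppose that $c$ is critical and that $\omega,\omega'$ have longest common prefix $ca$. By Lemma~\ref{lem:jets}(b), the phases of $W_b$ at the two points differ by $O(\|\xi_{ca}\|)$, which is $O((|ca|/|c|)^{1/2})$ by \eqref{scale}. Hence
\begin{equation}\label{weight}
\|W_b\|_c\ll|b|^{1/2}\qquad(c\in\cP).
\end{equation}
Together with \eqref{compare} this gives $\|\cL u\|\le C\|u\|$.

\begin{lem}\label{lem:step}
If $u$ vanishes outside the regular cylinders, then $\|\cL^mu\|\le Cm^2\|u\|$.
\end{lem}

\begin{proof}
Let $\cL_\lambda u$ be the part of $\cL^mu$ coming from the words $b$ with $\lambda\le\sigma^0(b)<\lambda+1$. The relevant integers $\lambda$ satisfy $\lambda\asymp m$, so it suffices to show that $\|\cL_\lambda u\|\ll m\|u\|$.

Partition $\Sigma$ by the shortest words $c$ with $\|\xi_c\|\le e^\lambda$. Each is a union of critical cylinders and has $\|\xi_c\|\asymp e^\lambda$. Fix one on which $\cL_\lambda u$ does not vanish identically. Then some $bc$ meets a regular critical cylinder. By \eqref{scale} these two words differ by $O(m)$ letters, so
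\[
\|\xi_c\|_\fm\le e^{O(m)-m^2}\le e^{-m^2/2},\qquad|\xi_c(1)|\asymp e^\lambda .
\]
By \eqref{scale2}, $\|\xi_{bc}\|\asymp1$ for every $b$ in the sum, and the critical cylinders inside $c$ have length $\asymp e^{-\lambda}|c|$.

\emph{Linearizing the phase.} Put
\[
y(\omega)=e^{\sigma^0(c)}\big(p^0(\omega)-p^0(\omega_c)\big),\qquad\theta_b=\xi_c(1)\,q^0_{b,c}.
\]
Then $y$ maps $c$ onto an interval of length $\asymp1$. We have $\theta_b\ll e^\lambda$, and by Lemma~\ref{lem:jets}(c) each unit interval contains $O(1)$ of the $\theta_b$.

For $\omega,\omega'\in c$ write $p(\omega)-p(\omega')=e^{-\sigma(c)}Y$. Then $Y^0=y(\omega)-y(\omega')$. Applying Lemma~\ref{lem:jets}(b) to the longest common prefix gives $\|Y\|\ll(\dist(\omega,\omega')/|c|)^{1/2}$. Applying it to $c$ gives
\begin{align*}
\xi\big(f_m(b\omega)-f_m(b\omega')\big)&=\xi_c\big(Yq_{b,c}+Ye^{-\sigma(c)}O(1)\big)\\
&=\theta_bY^0+O\Big(\|Y\|\big(\|\xi_c\|_\fm+e^\lambda\|e^{-\sigma(c)}\|\big)\Big).
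\end{align*}
The error is $O(\|Y\|)$, since $c$ is a long word when $\|\xi\|$ is large. Therefore on $c$,
\begin{equation}\label{linear}
\cL_\lambda u=\sum_bv_be^{i\theta_by},\qquad\|v_b\|_c\ll e^{-\lambda/2}\|u\|_{bc}.
\end{equation}

\emph{The large sieve.} For a function $G$ on $c$ let $\mathcal N(G)^2=\sum|a|\,\|G\|_a^2$, summed over the critical cylinders $a\subset c$. If $G=\sum_b\alpha_be^{i\theta_by}$ has constant coefficients, then the Sobolev inequality on each interval $y(a)$, followed by the large sieve, gives
\begin{equation}\label{sieve}
\mathcal N(G)^2\ll|c|\int_{y(c)}\big(|G|^2+e^{-2\lambda}|G'|^2\big)\,dy\ll|c|\sum_b|\alpha_b|^2 .
\end{equation}

To treat the variable coefficients $v_b$, let $\cP_k$ be the partition of $c$ into maximal cylinders of length at most $e^{-k}|c|$. It has $O(e^k)$ members. Choose $k_1=\lambda-O(1)$ so that each member of $\cP_{k_1}$ is a union of critical cylinders. Freezing $v_b$ at one point of each member of $\cP_k$, and taking successive differences, we get
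\[
v_b=\sum_{0\le k\le k_1}v_{b,k}+r_b .
\]
Here $v_{b,k}$ is constant on the members of $\cP_k$ and is $O(e^{-k/2}\|v_b\|_c)$, while $\|r_b\|_a\ll e^{-\lambda/2}\|v_b\|_c$ for each critical $a\subset c$.

Applying \eqref{sieve} once for each member of $\cP_k$ gives
\[
\mathcal N\Big(\sum_bv_{b,k}e^{i\theta_by}\Big)^2\ll e^k\cdot e^{-k}|c|\sum_b\|v_b\|_c^2 .
\]
The sum formed with the $r_b$ obeys the same bound by Cauchy--Schwarz, because it has $O(e^\lambda)$ terms and $\|e^{i\theta_by}\|_a\ll1$. Adding the $O(m)$ pieces and using \eqref{linear}, we find
\[
\mathcal N(\cL_\lambda u)^2\ll m^2\sum_b|bc|\,\|u\|_{bc}^2 .
\]
Now sum over $c$ and apply \eqref{compare}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sqrt}}
If $n(c)\ge n$ there is at most one term, so assume $n(c)<n$. Let $k$ be the largest integer less than $n/m$, and let
\[
\cT=\cL^{n-km}\psi_k\,\cL^m\psi_{k-1}\cdots\cL^m\psi_0 .
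\]
We claim that if $a$ extends $c$ and $n(a)\le n$, then
\begin{equation}\label{Tbound}
\|\cT\mathbf 1_a\|\ll\Theta|a|^{1/2}.
\end{equation}
Write $a=ba'$ with $n(b)=lm$ and $0\le n(a')<m$. The first $l$ blocks of $\cT$ turn $\mathbf 1_a$ into the function
\[
W_b(\omega)\,\mathbf 1_{a'}(\omega)\prod_{j<l}\psi_j(\tau^{jm}b\omega).
\]
All factors but the first are constant on critical cylinders. Indeed, by \eqref{scale}, prefixing at least $m$ letters to a critical word produces a word with a critical prefix. By \eqref{weight} the function therefore has norm $\ll|b|^{1/2}\ll C^m|a|^{1/2}$. Each remaining block costs $Cm^2$ by Lemma~\ref{lem:step}, except for at most $r+1$ blocks which cost $C^m$. This proves \eqref{Tbound}.

Choose a point $x_a$ in each of these cylinders. If $n(a)=n$ and $a$ contains a point of $\Per_n$, choose that point. Put
\[
Z_l=\sum_{n(a)=l}\cT\mathbf 1_a(x_a),\qquad n(c)\le l\le n .
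\]
The sum in the proposition is $Z_n$, since a word $a$ of $n$ letters can be prefixed to $x_a$ exactly when $a$ contains a point of $\Per_n$.

Let $c^*$ be the critical prefix of $c$. By \eqref{Tbound}, $\|\cT\mathbf 1_a\|_{c^*}\ll\Theta(|a|/|c^*|)^{1/2}$. In particular $Z_{n(c)}\ll\Theta$. If $a^-$ denotes $a$ without its last letter, then
\[
Z_{l+1}-Z_l=\sum_{n(a)=l+1}\big(\cT\mathbf 1_a(x_a)-\cT\mathbf 1_a(x_{a^-})\big)\ll\Theta\sum_{n(a)=l+1}\frac{|a|}{|c^*|}\le\Theta .
\]
Summing over $l$ finishes the proof. \qed

\section{The exceptional set}

We now take $K\ge2$ and show that most critical cylinders met by a typical orbit are regular, for all frequencies at once. For $B\ge2$, say that $\omega$ is \emph{$(\xi,B)$-singular} if it has a prefix $c$ with
\[
\|\xi_c\|\le B,\qquad\|\xi_c\|_\fm\ge1/B .
\]
We call such a prefix a \emph{witness}. It satisfies $1/B\le\|\xi_c\|\le B$.

\subsection{One frequency}

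\begin{lem}\label{lem:clt}
Let $B\ge2$ and $\eps_2>0$. For every sufficiently large $N$ there is a neighbourhood of $z_0$ in which the $(\zeta,B)$-singular set has measure at most $\eps_2$ whenever $e^{N/2}\le\|\zeta\|\le e^N$.
\end{lem}

\begin{proof}
For fixed $N$ only finitely many words can be witnesses. For $z$ near $z_0$, their values $\sigma(c)$ differ from those at $z_0$ by at most $1/2$. Replacing $B$ by $2B$, it thus suffices to show that at $z=z_0$ the measure of the singular set tends to zero along any sequence of $\zeta$ with $N=\log\|\zeta\|\to\infty$.

We use standard facts on Gibbs measures \cite{PP}. Since $\sum_{n(c)=n}|c|\asymp1$, the pressure of $-f^0$ vanishes for every $z$. The Gibbs measure $\mu$ of $-f^0$ at $z_0$ is comparable to $|\cdot|$. Differentiating the pressure in $z$ shows that the linear part $f^1$ of $f$ has $\mu$-mean zero.

The asymptotic covariance of $f^1$ is nondegenerate. Otherwise some component of $f^1$ is a coboundary, so that some nonzero tangent vector annihilates the differentials of all but finitely many primitive length functions. But the lengths of finitely many simple geodesics immerse Teichm\"uller space in a Euclidean space, and a mapping class moves these geodesics off any given finite set. (The covariance is in fact given by the Weil--Petersson metric \cite{McMullen}.)

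Let $c$ be the shortest prefix of $\omega$ with $\sigma^0(c)\ge N$. By the ergodic theorem, $n(c)/N$ converges almost surely to a positive constant. By the invariance principle \cite{DP}, the central limit theorem holds for Birkhoff sums of $f^1$ with this random number of terms.

Let $\delta_N$ be the automorphism $s\mapsto s/\sqrt N$ of $\cA$. Applying the ergodic theorem to the terms of degree at least two, we conclude that
\[
\delta_N\big(\sigma(c)-\sigma^0(c)\big)\longrightarrow Z\cdot s+A(s)
\]
in distribution. Here $Z$ is a nondegenerate Gaussian vector and $A$ is a fixed quadratic form.

By \eqref{scale}, a prefix $c'$ with $1/B\le\|\zeta_{c'}\|\le B$ differs from $c$ by $O(\log N)$ letters. So $V=\delta_N(e^{\sigma^0(c')-\sigma(c')})$ converges in distribution to $e^{-Z\cdot s-A(s)}$, simultaneously for all such $c'$. Let $\tilde\zeta$ be $\zeta\circ\delta_N^{-1}$ normalized to have norm one. Passing to a subsequence, we may assume that $\tilde\zeta\to\zeta^*\ne0$. For a monomial $s^\alpha$,
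\[
\frac{\zeta_{c'}(s^\alpha)}{\zeta_{c'}(1)}=N^{-|\alpha|/2}\,\frac{\tilde\zeta(Vs^\alpha)}{\tilde\zeta(V)} .
\]
The numerator on the right is bounded in probability. The denominator converges in distribution to $\zeta^*(e^{-Z\cdot s-A(s)})$. This is a nonzero polynomial in $Z$, because the elements $e^{-Z\cdot s}$ span $\cA$ and $e^{-A}$ is a unit. So it is almost surely nonzero.

Hence the maximum over $c'$ of $\|\zeta_{c'}\|_\fm/\|\zeta_{c'}\|$ tends to zero in probability. For a witness this ratio is at least $B^{-2}$.
\end{proof}

\subsection{All frequencies}
From now on $L$ is a large integer and $X=e^L$. Call $\xi$ \emph{admissible} if
\[
e^{\sqrt L}\le\|\xi\|\le X^{1/9}.
\]

\begin{prop}\label{prop:exc}
Let $B\ge2$ and $0<\eps_1<1$. After shrinking $U$, there is $\kappa_0>0$ such that for all large $L$ and all $z\in U$ there is a set $\cE\subset\Sigma$ with the following properties.
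\begin{enumerate}
\item[(a)] $\cE$ is a disjoint union of cylinders of length $\asymp X^{-1/6}$, and $|\cE|\ll X^{-\kappa_0}$.
\item[(b)] If no shift of $w\in\Per_n$ lies in $\cE$, then for every admissible $\xi$, at most $\eps_1n$ of the points $\tau^jw$, $0\le j<n$, are $(\xi,B)$-singular.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $n_0\asymp L$ so that all cylinders of at most $n_0$ letters have length at least $X^{-1/20}$. Let $\cE(\xi,B)$ be the set of $\omega$ for which more than $\eps_1n_0$ of the points $\tau^j\omega$, $0\le j<n_0$, are $(\xi,B)$-singular. Let $\cE$ be the union of these sets over all admissible $\xi$. Then (b) follows by averaging over the shifts of $w$.

A witness has length at least $X^{-1/9}L^{-O(1)}$, and $\frac1{20}+\frac19<\frac16$. So $\cE$ is a union of cylinders of length at least $X^{-1/6}$, which we subdivide as in (a).

There is a set of $L^{O(1)}$ admissible frequencies which contains, for each admissible $\xi$, some $\xi'$ with $\|\xi-\xi'\|\le L^{-2K-1}\|\xi\|$. By \eqref{scale}, every witness $c$ for $\xi$ has $\|\xi_c-\xi'_c\|\ll B/L$, so $\cE(\xi,B)\subset\cE(\xi',2B)$. It remains to show that $|\cE(\xi,2B)|$ is exponentially small in $L$, uniformly in $\xi$.

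Let $E_j$ be the event that $\tau^j\omega$ is $(\xi,2B)$-singular. Let $N$ be large, and let $t_j$ be the least $k>j$ for which the word $c=\omega_j\cdots\omega_{k-1}$ has $\|\xi_c\|\le e^N$. Put $\zeta=\xi_c$, so that $\|\zeta\|\asymp e^N$. A witness for $E_j$ must extend $c$, so $E_j$ forces $\tau^{t_j}\omega$ to be $(\zeta,CB)$-singular. By Lemma~\ref{lem:clt} and bounded distortion, we can choose $N$ and $U$ so that the probability of $E_j$, conditioned on $\omega_0\cdots\omega_{t_j-1}$, is at most $4^{-1/\eps_1}$.

By \eqref{scale} there is an integer $P$, depending on $N$ and $B$, such that whenever $i\le j-P$ and $k\ge t_j$, the word $c'=\omega_i\cdots\omega_{k-1}$ has $\|\xi_{c'}\|<1/(2B)$. Such a word is not a witness, so $E_i$ is determined by $\omega_0\cdots\omega_{t_j-1}$. By induction, if $j_1<\dots<j_r$ are congruent modulo $P$, then
\[
|E_{j_1}\cap\dots\cap E_{j_r}|\ll4^{-r/\eps_1}.
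\]
A point of $\cE(\xi,2B)$ lies in at least $\eps_1n_0/P$ of the $E_j$ with $j<n_0$ in some residue class modulo $P$. Summing over the subsets of each class gives $|\cE(\xi,2B)|\ll P\,2^{n_0/P}4^{-n_0/P}$, as required.
\end{proof}

\section{Counting near coincidences}

Let $Q$ be a cube of side $1/L$ with centre $z_1$, such that the concentric cube $3Q$ lies in $U$. Form the set $\cE$ at $z_1$. Call $w\in\Per$ \emph{exceptional} if some shift of $w$ lies in $\cE$, and \emph{typical} otherwise. Let $\cG$ be the set of typical $w$ with $|\ell_w(z)-L|\le1$ for some $z\in3Q$.

By Cauchy's estimates, $\sigma(c)$ varies by $O(1)$ on $3Q$ if $n(c)\ll L$. So for $w\in\cG$ we have $n(w)\asymp L$ and $\ell_w=L+O(1)$ on $3Q$, and each derivative of $\ell_w$ is $O(L)$. Put $D_k=\binom{d+k}{k}$.

\begin{prop}\label{prop:pairs}
Given $K\ge2$ and $\eps>0$, one can choose $B$ and $\eps_1$ in Proposition~\ref{prop:exc} so that the following holds. Let $z\in3Q$, $1\le k\le K$ and $1\le R\le X^{1/9}$. The number of pairs $w,w'\in\cG$ for which all derivatives of $\ell_w-\ell_{w'}$ at $z$ of orders $0,\dots,k$ are $O(1/R)$ is
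\[
\ll X^\eps\big(X^2R^{-D_k}+XR^2\big).
\]
\end{prop}

\begin{proof}
The indicator function of $\cG$ is not of the product form required in Proposition~\ref{prop:sqrt}. We therefore first cover $\cG$ by a small number of sets which are. All jets are taken at $z$ unless stated otherwise.

\emph{Classes.} Let $m$ be large, and let $n_1\asymp L^{1/3}$ be a multiple of $m$. By Lemma~\ref{lem:jets}(b) there is a function $\tilde f$ of the first $n_1$ letters with $\|f-\tilde f\|\le1/L$. For $w\in\Per_n$ with $n\asymp L$, cut the indices $0\le j<n$ into consecutive stretches of length $n_1$, the last possibly shorter. For each stretch record:
\begin{itemize}
\item the sums of $\tilde f(\tau^jw)$ over its first $m,2m,3m,\dots$ indices, with coefficients rounded to integers;
\item the sum over the whole stretch, with coefficients rounded to multiples of $1/L$.
\end{itemize}
A \emph{class} consists of all $w\in\Per_n$ with given $n$ and given records. For $m$ large, the number of classes is at most
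\[
m^{O(L/m)}L^{O(L/n_1)}\ll X^{\eps/10}.
\]
The indicator function of a class has the form $\prod_j\psi_j(\tau^{jm}w)$, where each $\psi_j$ depends on at most $2n_1$ letters. So the $\psi_j$ are constant on critical cylinders, for every admissible $\xi$.

If $w,w_0$ lie in the same class, then $f_j(w)-f_j(w_0)=O(m)$ for $j\le n$. Indeed, the complete stretches contribute $O(1)$ in total, and the remaining part contributes $O(m)$. By periodicity the same bound holds for all $j\ll L$.

\emph{Cancellation in a class.} Let $\mathcal C$ be a class containing some $w_0\in\cG$, and let $\xi$ be admissible. Suppose that $w\in\mathcal C$ and that $\tau^jw$ lies in a critical cylinder $c$ which is not regular. Let $c_0$ be the prefix of $\tau^jw_0$ with $n(c)$ letters. Then $\sigma(c_0)$, taken at $z_1$, is $\sigma(c)+O(m)$. Hence $\tau^jw_0$ is $(\xi,B)$-singular at $z_1$, where we take $B=e^{2m^2}$. So each $w\in\mathcal C$ has at most $\eps_1n$ such indices $j$.

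Split every $\psi_j$ into its regular and irregular parts, and expand the product. There are at most $2^{n/m+1}$ terms, and those with more than $\eps_1n$ irregular factors vanish on $\Per_n$. Apply Proposition~\ref{prop:sqrt} to the other terms, and sum over the $\|\xi\|L^{O(1)}$ critical cylinders. This gives
\[
\sum_{w\in\mathcal C}e^{-\ell_w/2+i\xi(J(w))}\ll\|\xi\|L^{O(1)}C^{m(\eps_1n+2)}(2Cm^2)^{n/m}\ll X^{\eps/10}\|\xi\|,
\]
on choosing first $m$ large and then $\eps_1$ small. Since $\ell_w=L+O(m)$ on $\mathcal C$, and $\sum_{w\in\Per_n}e^{-\ell_w}\ll1$, the same sum is trivially $O(X^{1/2})$ for every $\xi$.

\emph{Counting.} Let $Z(\xi)$ be the total of these sums over the classes meeting $\cG$. Identify $k$-jets with $\R^{D_k}$. Majorize the condition on $J(w)-J(w')$ by a nonnegative function whose Fourier transform is $O(R^{-D_k})$ and is supported in $\|\xi\|\le R$. Here $\xi$ ranges over the $D_k$-dimensional space of frequencies vanishing on $\fm^{k+1}$. The weights $e^{-\ell_w/2}$ are positive, and are $\asymp X^{-1/2}$ on $\cG$. So the number of pairs is
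\[
\ll XR^{-D_k}\int_{\|\xi\|\le R}|Z(\xi)|^2\,d\xi\ll X^{1+\eps/2}\big(XR^{-D_k}e^{D_k\sqrt L}+R^2\big),
\]
where we used the trivial bound for $\|\xi\|<e^{\sqrt L}$.
\end{proof}

\section{Averaging over the surface}

Fix a smooth $\phi\ge0$ supported in $[-1,1]$, with $\sum_{L\in\mathbb Z}\phi(u-L)=1$. Define measures on $\R$ by
\[
\nu=\sum_{w\in\Per}\frac{\ell_w}{n(w)}\phi(\ell_w-L)\,\delta_{\ell_w},\qquad
\nu_0=\phi(u-L)\sum_{1/2<s_j\le1}e^{s_ju}\,du,
\]
and write $\hat\nu(t)=\int e^{itu}d\nu(u)$. Set
\[
T_0=X^{6/25},\qquad\beta=\frac{6.4}{d+3}.
\]

\begin{prop}\label{prop:main}
Let $\eps>0$. After shrinking $U$, there is $0<\kappa\le1/100$ with the following property. For almost every $z\in U$ and all large $L$, we can write $\nu=\nu_\typ+\nu_\exc$ as a sum of positive measures such that:
\begin{enumerate}
\item[(i)] $\nu_\exc(I)\ll X^{1-\kappa}/T_0$ for every interval $I$ of length $1/T_0$;
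\item[(ii)] $\hat\nu_\exc(t)\ll X^{1/2-\kappa}|t|$ for $T_0\le|t|\le X$;
\item[(iii)] for $T_0\le T\le X$,
\[
\frac1T\int_{T\le|t|\le2T}|\hat\nu_\typ(t)|^2dt\ll
\begin{cases}X^{1+2/(d+3)+\eps}&\text{always},\\ X^{1+\eps}&\text{if }T\ge X^\beta.\end{cases}
\]
\end{enumerate}
\end{prop}

\subsection{Plan of proof}
Put $R_k=X^{1/(D_k+2)}$. These numbers decrease with $k$, and $R_1=X^{1/(d+3)}\le X^{1/9}$. Choose $K\ge2$ with $R_K^2\le X^{\eps/4}$, and apply Proposition~\ref{prop:pairs} with $\eps/4$. This fixes $B$, $\eps_1$, $U$ and $\kappa_0$, and we may assume $\kappa_0\le1/100$.

Shrink $U$ once more, and cover it by a grid of cubes $Q$ of side $1/L$. For $z\in Q$, let $\nu_\typ$ and $\nu_\exc$ be the contributions to $\nu$ of the typical and the exceptional $w$. We prove (i) and (ii) for every $z$, and (iii) on average over $z$.

\subsection{The exceptional part}
Let $\eta=\kappa_0/10$. Let $a$ be one of the cylinders making up $\cE$, let $n\asymp L$, and let $\mathcal J$ be a set of indices in $[0,n)$. Put
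\[
S(t)=\sum_{w\in\Per_n\cap\,a}\ell_w\phi(\ell_w-L)e^{it\ell_w}\prod_{j\in\mathcal J}\mathbf 1_{\Sigma\setminus\cE}(\tau^jw).
\]
Trivially $S(t)\ll LX|a|$. We claim that
\begin{equation}\label{damped}
S(t)\ll X^{1/2+\eta}(1+|t||a|)
\end{equation}
for $T_0\le|t|\le X$, and also for $X^\eta\le|t|\le T_0$ if $\mathcal J$ is empty.

To see this, write $u\phi(u-L)e^{u/2}=\int A(r)e^{iru}dr$, where $A(r)\ll_NLX^{1/2}(1+|r|)^{-N}$ for all $N$. The range $|r|>|t|/2$ is negligible. For the other $r$ we apply Proposition~\ref{prop:sqrt} with $K=0$ and $\xi=t+r$, so that there are no irregular factors. The block length $m$ is chosen anew, so large that $(Cm^2)^{n/m}\le X^{\eta/2}$.

The critical cylinders have length $\asymp1/|t|$. Thus $a$ is a disjoint union of $O(1+|t||a|)$ cylinders having a critical prefix. If $|t|\ge T_0$, the functions $\mathbf 1_\cE\circ\tau^j$ with $j<m$ are constant on critical cylinders, because $6/25>1/6$. So the product over $\mathcal J$, grouped into blocks of $m$ indices, has the required form. This proves \eqref{damped}.

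For (ii), classify the exceptional $w\in\Per_n$ by the last index $j<n$ with $\tau^jw\in\cE$, and take $\tau^jw$ as the new variable. This expresses $\hat\nu_\exc(t)$ as a sum over $n$, $j$ and $a$ of terms $S(t)/n$. Since $|t||a|\gg1$, we get
\[
\hat\nu_\exc(t)\ll LX^{1/2+\eta}|t||\cE|,
\]
which is (ii) with $\kappa=\kappa_0/2$.

For (i), we use the same change of variable and then drop the product over $\mathcal J$ by positivity. Majorize $\mathbf 1_I$ by a function whose Fourier transform is $O(1/T_0)$ and is supported in $[-T_0,T_0]$. Use the trivial bound for $|t|\le X^\eta$, and \eqref{damped} for larger $t$. Each pair $(n,a)$ then contributes
\[
\ll T_0^{-1}\big(LX^{1+\eta}|a|+X^{1/2+\eta}(T_0+T_0^2|a|)\big)\ll X^{1+2\eta}|a|/T_0 .
\]
Summing over $n$ and $a$ gives (i).

\subsection{The typical part}
Now let $\eta=1/(1000d)$. For a pair $w,w'\in\cG$ write $h=\ell_w-\ell_{w'}$, and define the resonant set
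\[
E(w,w')=\big\{z\in2Q:\ |h(z)|\le X^{2\eta}/T,\ \ |\nabla h(z)|\le X^\eta T^{-1/2}\big\}.
\]
We claim that
\begin{equation}\label{resonant}
\int_Q\frac1T\int_{T\le|t|\le2T}|\hat\nu_\typ(t)|^2dt\,dz\ll1+\sum_{w,w'\in\cG}\operatorname{vol}E(w,w').
\end{equation}
Indeed, $|\hat\nu_\typ|$ is even in $t$. So the left side is bounded by a constant times the integral over $z\in2Q$ of
\[
\iint\Omega(r,v)\,\big|\hat\nu_\typ(Tr;\,z+T^{-1/2}v)\big|^2\,dr\,dv,
\]
where the second argument indicates the surface, and $\Omega\ge0$ is a fixed smooth function supported in $\frac12\le r\le3$, $|v|\le1$. Expand the square. A pair $w,w'$ has phase
\[
r\big(Th(z)+T^{1/2}\nabla h(z)\cdot v+E_0(v)\big),
\]
where $E_0$ and each of its derivatives are $O(L)$. The amplitude is $O(1)$, and each of its derivatives is $L^{O(1)}$. Repeated integration by parts in $v$ shows that the pair is negligible unless $|\nabla h(z)|\le X^\eta T^{-1/2}$. In that case, integration by parts in $r$ shows that it is negligible unless $|h(z)|\le X^{2\eta}/T$. This proves \eqref{resonant}.

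Write $|\nabla^jh|$ for the maximum of $|\partial_v^jh|$ over unit vectors $v$. Let $F_k(w,w')$ be the set of $z\in3Q$ where $|\nabla^jh|\le2/R_k$ for all $0\le j\le k$. Since $X^2R_k^{-D_k}=XR_k^2$, Proposition~\ref{prop:pairs} gives
\begin{equation}\label{Fk}
\sum_{w,w'\in\cG}\operatorname{vol}F_k(w,w')\ll X^{1+\eps/4}R_k^2\operatorname{vol}Q .
\end{equation}
For $T\ge T_0$ we have $E(w,w')\subset F_1(w,w')$, because $\frac3{25}-\eta>\frac19$. This gives the first bound in (iii) on average.

Now let $T\ge X^\beta$ as well. The points of $E(w,w')$ at which $|\nabla^kh|\le1/R_k$ for all $2\le k\le K$ lie in $F_K(w,w')$. By \eqref{Fk} they contribute $O(X^{1+\eps/2}\operatorname{vol}Q)$. Every other point has a least $k\in[2,K]$ with $|\nabla^kh|>1/R_k$. Let $E_k(w,w')$ be the set of points with a given $k$.

Divide space into cubes of side $\rho=1/(L^2R_{k-1})$. On each of them the derivatives of $h$ vary by $O(L\rho)$. So a cube which meets $E_k(w,w')$ is contained in $F_{k-1}(w,w')$, and throughout it $|\partial_v^kh|\ge1/(2R_k)$ for some fixed unit vector $v$.

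If a real function on an interval has $k$-th derivative at least $\lambda$ in absolute value, then the set where its absolute value is at most $\delta$ has measure $O_k((\delta/\lambda)^{1/k})$. We apply this along the lines parallel to $v$, and obtain
\[
\operatorname{vol}E_k(w,w')\ll\rho^{-1}\big(X^{2\eta}R_k/T\big)^{1/k}\operatorname{vol}F_{k-1}(w,w').
\]
By \eqref{Fk}, the sum over all pairs is
\begin{equation}\label{Ek}
\ll L^2X^{1+\eps/4}\big(X^{2\eta}R_{k-1}^{3k}R_k/T\big)^{1/k}\operatorname{vol}Q .
\end{equation}
For $k\ge2$ and $d\ge6$ we have
\[
D_{k-1}+2\ge3+(k-1)d\ge\tfrac k2(d+3),\qquad D_k+2\ge D_2+2\ge\tfrac{10}3(d+3).
\]
Hence $R_{k-1}^{3k}R_k\le X^{6.3/(d+3)}$, and the bracket in \eqref{Ek} is at most $1$.

Summing over the cubes $Q$, we obtain both bounds of (iii) on average over $z\in U$, with $\eps/2$ in place of $\eps$ and an extra factor $L^{O(1)}$. It suffices to treat $O(L)$ values of $T$ for each $L$. Markov's inequality and the Borel--Cantelli lemma then give (iii) for almost every $z$. This proves Proposition~\ref{prop:main}. \qed

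\section{Proof of the main theorems}

Countably many of the neighbourhoods in Proposition~\ref{prop:main} cover Teichm\"uller space, and finitely many cover a compact set. In Theorems~\ref{thm:aa} and \ref{thm:lower} it suffices to treat a sequence of values of $\eps$ tending to zero. So we fix $0<\eps\le1/100$, apply Proposition~\ref{prop:main} with $\eps/10$, and fix a surface for which its conclusion holds. Implied constants may now depend on this surface.

\subsection{Low frequencies}
Selberg's trace formula (see \cite[Chapter 9]{Buser}) gives
\begin{equation}\label{STF}
\hat\nu(t)-\hat\nu_0(t)\ll X^{1/2}(1+|t|).
\end{equation}
To see this, apply it to the even function which equals $2\sinh(u/2)\phi(u-L)e^{itu}$ for $u>0$. By \eqref{coding}, the closed geodesics contribute $\hat\nu(t)+O(1)$. The eigenvalues below $1/4$ contribute $\hat\nu_0(t)+O(X^{1/2})$. At real $r$ the Fourier transform of the test function is $O(X^{1/2}(1+||r|-|t||)^{-3})$. There are $O(1+r)$ spectral parameters in $[r,r+1]$, so the remaining eigenvalues and the identity term contribute $O(X^{1/2}(1+|t|))$.

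Note also that $\nu_0$ has density $O(X)$, and that $\hat\nu_0(t)\ll_NX|t|^{-N}$ is negligible for $|t|\ge T_0$.

\subsection{Proof of Theorem~\ref{thm:pgt}}
Let $T=X^{1/4+\kappa/2}$, and let $I\subset[L-1,L+1]$ be an interval. We use Selberg's majorant and minorant of $\mathbf 1_I$ \cite[Chapter 1]{Montgomery}. Their difference has integral $O(1/T)$, and their Fourier transforms are $O(1/(1+|t|))$ and are supported in $[-T,T]$. Since $\nu$ is positive,
\[
\nu(I)-\nu_0(I)\ll\frac XT+\int_{|t|\le T}\frac{|\hat\nu(t)-\hat\nu_0(t)|}{1+|t|}\,dt .
\]
By \eqref{STF}, the range $|t|\le T_0$ contributes $O(X^{1/2}T_0)=O(X^{0.74})$. In the remaining range, $\nu_\exc$ contributes $O(X^{1/2-\kappa}T)$ by (ii), and $\nu_\typ$ contributes $O(X^{11/18+\eps})$ by (iii) and Cauchy--Schwarz. Therefore
\[
\nu(I)-\nu_0(I)\ll X^{3/4-\kappa/2}.
\]
Take $I=[L-1,L+1]\cap(-\infty,\log x]$, sum over $L$, and use \eqref{coding}. The theorem follows, with $\delta$ half the least of the finitely many values of $\kappa$ needed to cover $\mathcal K$. \qed

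\subsection{Smoothing}
Let $k\ge0$ be smooth, supported in $[-1,1]$, with integral $1$. Put $k_T(u)=Tk(Tu)$ and $\Delta=(\nu-\nu_0)*k_T$. For an interval $I$, let $I^+$ and $I^-$ be obtained by enlarging and shrinking $I$ by $1/T$ at both ends. By positivity,
\begin{equation}\label{sandwich}
\int_{I^-}\Delta-O(X/T)\le\nu(I)-\nu_0(I)\le\int_{I^+}\Delta+O(X/T).
\end{equation}

Fix a Schwartz function $P$ with $\hat P=1$ on $[-1,1]$ and $\hat P=0$ outside $[-2,2]$, and put $P_0(u)=T_0P(T_0u)$. Then
\[
\Delta=\Delta_\typ+\nu_\exc*k_T+(\nu-\nu_0)*k_T*P_0-\nu_\exc*k_T*P_0,
\]
where $\Delta_\typ=(\nu_\typ-\nu_0)*(k_T-k_T*P_0)$ has Fourier transform supported in $|t|\ge T_0$. The third term is $O(X^{1/2}T_0^2)=O(X^{0.98})$ by \eqref{STF}, and the fourth is $O(X^{1-\kappa})$ by (i). Hence, pointwise,
\begin{equation}\label{Delta}
\Delta=\Delta_\typ+\nu_\exc*k_T+O(X^{1-\kappa}).
\end{equation}
The middle term is nonnegative, and has integral $O(X^{1-\kappa})$ by (i). In what follows $T\le X^{1-\eps/2}$, so the rapid decay of $\hat k$ makes the frequencies $|t|\ge X$ negligible. The letter $\delta$ denotes a positive constant which may decrease from line to line.

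\subsection{Proof of Theorem~\ref{thm:aa}}
Take $T=X^{1-\eps/2}$. By Plancherel's theorem and (iii),
\[
\int|\Delta_\typ|^2\ll X^{\beta+1+2/(d+3)+\eps/10}+TX^{1+\eps/10}\ll X^{2-2\delta},
\]
since $\beta+2/(d+3)=8.4/(d+3)\le14/15$. The function $\Delta$ is supported in an interval of bounded length, so \eqref{Delta} gives $\int|\Delta|\ll X^{1-\delta}$.

Let $Y\asymp X$ and $Y^\eps\le H\le Y$, and put $I_x=(\log x,\log(x+H)]$. A given point lies in $I_x^+$ for a set of $x\in[Y,2Y]$ of measure $O(H)$. So \eqref{sandwich} gives
\[
\frac1Y\int_Y^{2Y}|\nu(I_x)-\nu_0(I_x)|\,dx\ll HX^{-\delta}+X^{\eps/2}\ll HX^{-\delta}.
\]
Sum over the $O(1)$ integers $L$ for which $[L-1,L+1]$ meets some $I_x$. By \eqref{coding}, the terms $\nu(I_x)$ add up to $\Psi_M(x;H)+O(1)$. The terms $\nu_0(I_x)$ add up to $H+O(HX^{-\delta})$, since $s_j<1$ for $j\ge1$. This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}
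Take $T=X^{1-\theta_g-\eps/2}$. We bound $\sup|\Delta_\typ|$ by the $L^1$ norm of its Fourier transform, using (iii) and Cauchy--Schwarz on dyadic ranges. For $g=2$ this gives
\[
\sup|\Delta_\typ|\ll TX^{11/18+\eps/10}\ll X^{1-\delta}.
\]
For $g\ge3$ we have $d\ge12$, and we get
\[
\sup|\Delta_\typ|\ll X^{\beta+1/2+1/(d+3)+\eps/10}+TX^{1/2+\eps/10}\ll X^{1-\delta},
\]
because $\beta+\frac12+\frac1{d+3}\le\frac{149}{150}$.

In both cases \eqref{Delta} shows that $\Delta\ge-O(X^{1-\delta})$ everywhere. So for $x\asymp X$ and $x^{\theta_g+\eps}\le H\le x$, \eqref{sandwich} gives
\[
\nu(I_x)\ge\nu_0(I_x)-O\big(HX^{-\delta}+X^{\theta_g+\eps/2}\big).
\]
Summing over $L$ as before proves the theorem. \qed

\end{document}
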